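# Conjugacy classes of piecewise affine interval maps: expansion, analytic structure and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galeeva, Martens and Tresser proved that the conjugacy class of an eventually expanding piecewise affine map with $d$ turning points lies in a topological hypersurface of the $(2d+2)$-dimensional parameter space. We prove their conjecture that eventual expansion is equivalent to the absence of periodic attractors. We then determine the classes. Each lies in a real-analytic submanifold of codimension at least $3$. If there is one attractor, the class is itself a real-analytic submanifold of codimension exactly $d+2$, and for transitive maps it is a $d$-cell. With several attractors, every semialgebraic set given by integer equations and strict inequalities occurs as a class, up to a Euclidean factor.

## 1. Introduction

Let $I=[0,1]$ and $d\ge1$. Let $\mathcal F_d$ be the set of continuous maps $f:I\to I$ for which there are points $0=c_0<c_1<\dots<c_{d+1}=1$ such that $f$ is affine on each *lap* $I_i=[c_i,c_{i+1}]$, with nonzero slopes of alternating signs. The *turning points* $c_1,\dots,c_d$ and the values $f(c_0),\dots,f(c_{d+1})$ embed $\mathcal F_d$ in $\mathbb R^{2d+2}$. We write $s_i$ for the absolute slope on $I_i$, and
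$$t(f)=(-\log s_0,\dots,-\log s_d).$$

Let $\mathcal E_d\subset\mathcal F_d$ consist of the *eventually expanding* maps: those for which some $n$ satisfies $|(f^n)'|>1$ wherever this derivative exists. Let $[f]$ be the set of maps in $\mathcal F_d$ conjugate to $f$ by an increasing homeomorphism. Decreasing conjugacies only add the mirror image of $[f]$.

We say that $f$ has a *periodic attractor* if some iterate maps a nondegenerate interval injectively into itself. This is a topological property. It includes intervals of neutral periodic points, which obviously also prevent expansion.

An *attractor* of $f\in\mathcal E_d$ is a finite union $A$ of nondegenerate closed intervals such that $f(A)=A$ and $f|A$ is transitive. Distinct attractors have disjoint interiors, and each interior contains a turning point. Their number $k$ satisfies $1\le k\le d$.

### Previous results

Galeeva, Martens and Tresser [GMT, Theorem C] proved that the class of $f\in\mathcal E_d$ is contained in a submanifold of codimension one. In general their proof gives only a continuous submanifold, and they left its analyticity open. They also conjectured that a piecewise affine map without periodic attractors is eventually expanding.

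The closest other results known to me are these.

* Martens and Tresser [MT] excluded infinitely renormalizable maps, as a step towards that conjecture.
* For expanding skew tent maps ($d=1$), the kneading classes are curves [MV]. These curves are $C^1$, and their tangents are given by the invariant density [BK].
* Topological classes are smooth manifolds of finite codimension in infinite-dimensional spaces of piecewise smooth expanding maps [BS, GS]. This does not determine their intersection with $\mathcal F_d$.
* Extending Parry's constant slope models [Pa], Rugh and Tan Lei [RT] constructed semiconjugacies to maps with prescribed slope ratios, assuming a pressure gap. Buzzi [Bu] proved such a gap for continuous transitive maps. For transitive maps, Theorem 1 and the surjectivity in Theorem 2(c) can be deduced from these two works. Our proofs do not use them.

### New results

**Theorem 1.** *A map in $\mathcal F_d$ is eventually expanding if and only if it has no periodic attractor.*

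This is the conjecture of [GMT], for any number of turning points and without transitivity. In particular, $[f]\subset\mathcal E_d$ whenever $f\in\mathcal E_d$.

Put $\mathbf 1=(1,\dots,1)$ and $\Delta_k=\{a\in(0,\infty)^k:\sum a_j=1\}$.

**Theorem 2.** *Let $f\in\mathcal F_d$ have no periodic attractor, and let $k$ be its number of attractors. There are real-analytic functions $P_1,\dots,P_k$ on $\mathbb R^{d+1}$ with $P_j(t+s\mathbf 1)=P_j(t)+s$, an open set $O\subset\mathbb R^{d+1}$, and a real-analytic embedding $\Psi:O\times\Delta_k\to\mathbb R^{2d+2}$ such that*
$$[f]=\Psi(Z\times\Delta_k),\qquad Z=\{t\in O:P_1(t)=\dots=P_k(t)=0\}.$$
*The map $\Psi(t,a)$ has absolute slopes $e^{-t_i}$. Moreover:*

*(a) $[f]$ is contained in a real-analytic submanifold of $\mathbb R^{2d+2}$ of codimension $d+3-k\ge3$.*

*(b) If $k=1$, then $[f]$ is a real-analytic submanifold of dimension $d$. For any $k$, the same holds near each $g\in[f]$ whose $k$ ergodic absolutely continuous invariant probabilities have linearly independent vectors of lap masses.*

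*(c) If $f$ is transitive, the slope ratios $(s_1/s_0,\dots,s_d/s_0)$ define a real-analytic diffeomorphism $[f]\to(0,\infty)^d$.*

Part (a) settles the analyticity question of [GMT] and improves the codimension in every case. The next theorem, an analogue of Mnëv's universality theorem [Mn], shows that (b) cannot hold without a hypothesis.

**Theorem 3.** *Let $V\subset\mathbb R^n$ be nonempty and defined by finitely many polynomial equations and strict inequalities with integer coefficients. There are $d$, $N$ and a Markov map $f\in\mathcal E_d$ such that $[f]$ is homeomorphic to $V\times\mathbb R^N$.*

Thus a class can be disconnected, can have components of different dimensions, and can fail to be a topological manifold (take $V=\{xy=0\}$).

### Results used

Besides basic ergodic theory and analytic perturbation theory [Ka], we use four results.

**(R1)** [Ma] Let $K$ be a compact forward invariant set of a $C^2$ interval map $g$. If $K$ contains no critical point and all its periodic points are hyperbolic repelling, then $|(g^n)'|\ge C\theta^n$ on $K$ for some $C>0$ and $\theta>1$.

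**(R2)** [MT, Theorem C] A map in $\mathcal F_d$ has no nested sequence of cycles of pairwise disjoint closed intervals with periods tending to infinity.

**(R3)** [LY, HK; BG, Chapters 5, 7, 8] Let $T$ be an eventually expanding piecewise affine self-map of a finite union of compact intervals. Its Perron–Frobenius operator on the space $BV$ of functions of bounded variation has spectral radius $1$ and essential spectral radius less than $1$. The eigenvalue $1$ is semisimple, and its eigenspace is spanned by the densities of the ergodic absolutely continuous invariant probabilities. Taking supports gives a bijection from these measures to the attractors. Almost every orbit enters an attractor.

**(R4)** [Ru, Chapter 2] For a continuous transitive piecewise monotone interval map, finitely many images of any nondegenerate interval cover the whole interval.

## 2. Proof of Theorem 1

An eventually expanding map clearly has no periodic attractor. For the rest of this section, assume that $f\in\mathcal F_d$ has no periodic attractor. The map $f$ acts on one-sided germs $x^\pm$, and our assumption implies that every periodic germ has multiplier greater than $1$. Put $\kappa=\max s_i/\min s_i$.

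**Proposition 4.** *Every non-atomic ergodic invariant probability $\mu$ satisfies $\chi:=\int\log|f'|\,d\mu>0$.*

The set $K=\operatorname{supp}\mu$ is compact, perfect and forward invariant. Call a turning point *two-sided* if $K$ accumulates on it from both sides. Say that $K$ is *thin* at $c\in K$ if for every $R>1$ there are arbitrarily small $r>0$ with
$$K\cap\{x:r<|x-c|<Rr\}=\emptyset.\tag{1}$$
We prove the proposition in three cases, which cover all possibilities.

### 2.1. No turning point is two-sided

Assign each turning point in $K$ to the lap from which $K$ accumulates on it. This partitions $K$ into compact sets $K_i\subset I_i$ with disjoint convex hulls. Choose a smooth self-map $\tilde f$ of $[-1,2]$ that agrees near each $K_i$ with the affine extension of $f|I_i$.

Let $p\in K$ have period $q$ and $\tilde f$-multiplier $\lambda$. Choose a side from which $K$ accumulates on $p$. On a small interval on that side, $f^{2q}$ and $\tilde f^{2q}$ are affine and agree at infinitely many points. So $f^{2q}$ has slope $\lambda^2$ there, and hence $\lambda^2>1$. Now (R1) gives $\chi>0$.

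### 2.2. $K$ is not thin at some two-sided turning point $c$

We compare the spacings of a random sample with those of its image. The argument is a metric relative of the interwinding argument of [MT].

For a finite set $X=\{x_1<\dots<x_n\}$, put $\Pi(X)=\prod_{l<n}(x_{l+1}-x_l)$. For a tree $T$ with vertices in $\mathbb R$, let $w(T)$ be the product of its edge lengths. Every spanning tree $T$ of a finite set $Y$ satisfies
$$w(T)\ge\Pi(Y).\tag{2}$$
Indeed, suppose an edge $[y,y'']$ skips a vertex $y'$. After deleting that edge, one of the shorter edges $[y,y']$, $[y',y'']$ reconnects the tree. Repeating this leads to the monotone path.

Let $X\subset K$ be finite and contain no turning point, and suppose $f|X$ is injective. Let $T$ be the path on $f(X)$ that joins the images of consecutive points of $X$. At most $d$ gaps of $X$ contain a turning point, so
$$w(T)\le C_0\,\Pi(X)\prod_{x\in X}|f'(x)|,\qquad C_0=\kappa^d/\min s_i .$$

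On the two laps adjacent to $c$, put $u(x)=|f(x)-f(c)|$. Let $u_1<u_2<\cdots$ be the values of $u$ at the points of $X$ in these laps. Colour each value by the side of $c$ from which it comes. The corresponding vertices span a subpath of $T$. In it, each $u_l$ with $l\ge2$ is joined to the preceding value of the same colour, or to $u_1$ if there is none. Call that value $u_{\sigma(l)}$.

Replacing this subpath by the monotone path through the same vertices divides $w(T)$ by
$$\Gamma(X)=\prod_{l\ge2}\frac{u_l-u_{\sigma(l)}}{u_l-u_{l-1}},$$
a product in which every factor is at least $1$. By (2),
$$\Pi(fX)\le \frac{C_0}{\Gamma(X)}\,\Pi(X)\prod_{x\in X}|f'(x)|.\tag{3}$$

**Claim.** *For every $M$ there is $\delta>0$ such that $\Gamma(X)\ge M$ whenever $X$ is $\delta$-dense in $K$.*

*Proof.* Since $K$ is not thin at $c$, there is $R>1$ such that $u(K)$ meets $(\rho,R\rho)$ for all small $\rho$.

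Fix $m$. Choose $2m+2$ points of $K\setminus\{c\}$ close to $c$, alternately on its two sides, whose $u$-values increase by a factor greater than $2$ at each step. If $\delta$ is small, then among the $u_l$ there are values $v_1<\dots<v_{2m+2}$ close to these, of alternating colours, with $v_{j+1}>2v_j$.

For small $\delta$ we also have $b\le4Ra$ for any two consecutive values $a<b$ among the $u_l$ in $[v_1,v_{2m+2}]$. Otherwise, a point of $K$ with $u$-value in $(2a,2Ra)$ would have no point of $X$ within distance $\delta$.

Let $a_1<a_2<\cdots$ be those $u_l$ whose successor has the other colour, and let $b_i$ be the successor of $a_i$. Then $b_{i+1}$ is joined to $a_i$. If $a_{i+1}\in[v_1,v_{2m+2})$, the corresponding factor of $\Gamma$ is
$$1+\frac{a_{i+1}-a_i}{b_{i+1}-a_{i+1}}\ge1+\frac1{4R}\,\frac{a_{i+1}-a_i}{a_{i+1}} .$$
Each interval $[v_j,v_{j+1})$ contains some $a_{i(j)}$, and $a_{i(j+2)}>2a_{i(j)}$. Therefore
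$$\sum_{i(j)\le i<i(j+2)}\frac{a_{i+1}-a_i}{a_{i+1}}\ge\frac12 .$$
Summing over $j=1,3,\dots,2m-1$ gives $\Gamma(X)\ge1+m/(8R)$. Since $m$ is arbitrary, the claim follows. ∎

Take $M>\max(1,C_0)^2$ and the corresponding $\delta$. Let $X$ consist of $n$ independent points with law $\mu$, where $n$ is so large that $X$ is $\delta$-dense in $K$ with probability at least $1/2$. Since $\mu$ is invariant and non-atomic, (3) applies almost surely. Thus $\Phi=\log\Pi$ satisfies
$$\Phi(fX)-\Phi(X)\le\psi(X):=\log C_0+\sum_{x\in X}\log|f'(x)|-(\log M)\,1_{\{X\text{ is }\delta\text{-dense}\}} .$$

The map $f\times\dots\times f$ preserves $\mu^n$, the function $\Phi$ is finite almost everywhere, and $\psi$ is bounded. By Poincaré recurrence, $\Phi$ is bounded along a subsequence of almost every orbit. So the Birkhoff limit of $\psi$ is nonnegative almost everywhere, and $\int\psi\,d\mu^n\ge0$. Hence
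$$n\chi\ge\tfrac12\log M-\log C_0>0 .$$

### 2.3. $K$ is thin at some point $c\in K$

Put $C=4(d+1)^{d+1}\kappa^{d+1}$ and fix $R>C(C+4)$. Let $\eta>0$ be smaller than the distance from $K$ to every turning point outside $K$. Choose $r$ satisfying (1), so small that $U=(c-Rr,c+Rr)\cap I$ satisfies
$$\mu(U)<\inf_{y\in K}\mu\big(B(y,\eta/C^2)\big).\tag{4}$$
This is possible because the infimum is positive and $\mu$ has no atoms. The set $E=K\cap U=K\cap[c-r,c+r]$ is compact and has positive measure.

Take $x\in E$ whose orbit avoids the turning points and first returns to $E$ at time $n$. For $0\le m<n$, define:

* $x_m=f^m(x)$ and $D_m=|(f^{n-m})'(x_m)|$;
* $W_m$, the component of $f^{-(n-m)}(U)$ containing $x_m$;
* $H_m$, the convex hull of $K\cap W_m$.

We prove the following by downward induction on $m$:

(i) every turning point of $f$ in $W_m$ belongs to $K$;

(ii) $W_m\cap E=\emptyset$ if $m>0$.

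Assume both statements for all indices strictly between $m$ and $n$. Then no turning point $e$ lies in $W_j\cap W_{j'}$ with $m<j<j'<n$. Otherwise $e\in K$ by (i), and $f^{n-j'}(e)$ would lie in $E\cap W_{j+n-j'}$, contrary to (ii).

So at most $d+1$ of the intervals $W_m,\dots,W_{n-1}$ contain turning points. Consequently $F=f^{n-m}|W_m$ has at most $(d+1)^{d+1}$ affine pieces, and its absolute slopes are within a factor $\kappa^{d+1}$ of $D_m$. Since $F(W_m)\subset U$ and $|F(x_m)-c|\le r$, we obtain
$$I\cap B\Big(x_m,\frac{Rr}{CD_m}\Big)\subset W_m,\qquad |W_m|\le\frac{CRr}{D_m}.\tag{5}$$
Invariance gives $\mu(W_m)\le\mu(U)$. By (4) and (5), $|W_m|<\eta$. This proves (i).

By (i), $F$ maps its own turning points into $K\cap U=E$. It also maps $K\cap W_m$ into $E$. Hence it maps $H_m$ into the convex hull $H$ of $E$, and
$$|H_m|\le Cr/D_m.\tag{6}$$
It follows that
$$W_m\cap E\ne\emptyset\ \text{ and }\ D_m\le2\quad\Longrightarrow\quad E\subset W_m.\tag{7}$$
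Indeed, every point of $E$ is then within $Cr/D_m+2r\le(C+4)r/D_m$ of $x_m$, and (5) applies.

Suppose now that $m>0$ and $W_m$ meets $E$. Since $x_m\notin U$, we have $|H_m|\ge(R-1)r$. So $D_m\le2$ by (6). Then (7) gives $x\in W_m$, and therefore $f^{n-m}(x)\in E$. This contradicts the definition of $n$, proves (ii), and completes the induction.

Assume that $\chi\le0$. By Kac's formula, $\chi=\int_E\log D_0\,d\mu$, so we can choose $x$ with $D_0\le2$. Then $E\subset W_0$ by (7), and hence $f^n(H)\subset H$.

For $0<m<n$, the interval $W_m\supset f^m(H)$ misses the endpoints of $H$ and contains $x_m\notin H$. So it is disjoint from $H$. It follows that $H,f(H),\dots,f^{n-1}(H)$ form a cycle of pairwise disjoint closed intervals. Every point of $E$ has return time $n$, so $n\mu(E)=1$.

Letting $r\to0$ through values satisfying (1) produces nested cycles with periods tending to infinity. This contradicts (R2), and Proposition 4 is proved. ∎

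### 2.4. Uniform expansion

Let $\hat I\subset I\times\{0,\dots,d\}^{\mathbb N}$ be the closure of the set of pairs $(x,\text{itinerary of }x)$, where the orbit of $x$ avoids the turning points. The map $f\times\text{shift}$ and the function $\varphi(x,\omega)=\log s_{\omega_0}$ are continuous on this compact space. The points of $\hat I$ above $x$ are given by the itineraries of the germs $x^\pm$.

Suppose $f$ is not eventually expanding. Then for every $n$, some Birkhoff sum of $\varphi$ of length $n$ is nonpositive. Taking a limit of empirical measures and then an ergodic component, we find an ergodic measure $\hat\mu$ with $\int\varphi\,d\hat\mu\le0$.

By Proposition 4, the projection of $\hat\mu$ to $I$ has an atom, so it is carried by a periodic orbit. Hence $\hat\mu$ is carried by a periodic orbit $(p,\omega)$, where $\omega$ is the itinerary of a germ at $p$. The orbit of this germ is finite, and it ends in a periodic germ with multiplier at most $1$. This contradiction proves Theorem 1. ∎

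## 3. Proof of Theorem 2

Fix $f\in\mathcal E_d$. For $t\in\mathbb C^{d+1}$, define
$$L_t\varphi=\sum_{i=0}^d e^{t_i}\,1_{f(I_i)}\cdot\varphi\circ(f|I_i)^{-1}.$$
This is an entire family of bounded operators on $BV$, where functions that agree off a countable set are identified.

For real $t$, a non-atomic measure $m$ satisfies $m\circ L_t=m$ exactly when
$$m(J)=e^{t_i}m(fJ)\quad\text{for all intervals }J\subset I_i .\tag{8}$$
If such an $m$ is a probability with full support, then $h(x)=m[0,x]$ conjugates $f$ to a map $g\in\mathcal F_d$ with $t(g)=t$. Every $g\in[f]$ arises in this way. The increasing conjugacy $h$ is unique, because it preserves itineraries and itineraries separate points. We therefore have to classify the solutions of (8).

### 3.1. One attractor

**Proposition 5.** *Let $A$ be an attractor of $f$. For $t\in\mathbb R^{d+1}$, let $e^{P(t)}$ be the spectral radius of $L_t$ on $BV(A)$. Then $e^{P(t)}$ is an isolated, algebraically simple eigenvalue. Its eigenfunctional is a non-atomic probability $\nu_t$ with support $A$. Both $P(t)$ and $\nu_t\in BV(A)^*$ depend real-analytically on $t$.*

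*Proof.* Consider the positive functionals $m$ with $m(1)=1$ on step functions on $A$, taken modulo finite sets. They form a compact convex set in the topology of pointwise convergence. Since $f(A)=A$, the function $L_t1$ is bounded away from zero on $A$. By the Schauder–Tychonoff theorem, the map $m\mapsto m\circ L_t/m(L_t1)$ has a fixed point $m$.

Adding a multiple of $\mathbf 1$ to $t$ only rescales $L_t$. So we may assume that the finitely additive interval function $m$ satisfies (8) on $A$.

The components of $A$ are cyclically permuted. Let $H=[a,b]$ be one of them, and let $F=f^p|H$ be its return map, which is transitive. By (8) and (R4), $m$ is positive on every nondegenerate interval in $A$. Thus $h(x)=m[a,x]$ is strictly increasing on $H$. We show that it is continuous.

On each lap of $F$, the first $p$ symbols of the $f$-itinerary are constant. So $F$ multiplies $m$ by a constant on that lap. Interpolating affinely, we obtain a continuous piecewise affine self-map $g$ of $[0,m(H)]$, with nonzero slopes of alternating signs, such that $g\circ h=h\circ F$.

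For a germ $\xi$ at $x$, let $D(\xi)$ be the interval between $h(x)$ and the corresponding one-sided limit of $h$. The map $g$ sends $D(\xi)$ affinely onto $D(F\xi)$. Collapsing these intervals gives a continuous monotone map $\pi$ with $\pi\circ h=\mathrm{id}$ and $\pi\circ g=F\circ\pi$.

Suppose that some $g^n$ maps a nondegenerate interval $J$ injectively into itself. If $\pi(J)$ were nondegenerate, all iterates of $F$ would be injective on its interior, which eventual expansion forbids. So $\pi(J)$ is a periodic point, and $D(\xi)$ is nondegenerate for some germ $\xi$ at that point. Replacing $\xi$ by an iterate, we may assume that $F^q\xi=\xi$ for some $q\ge1$.

Since $g^q$ maps $D(\xi)$ onto itself, $F^q$ multiplies $m$ by $1$ near $\xi$. But a small one-sided interval $W$ representing $\xi$ satisfies $F^q(W)\supsetneq W$, because $f$ is eventually expanding. Then $m(F^q(W)\setminus W)=0$, a contradiction.

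Thus $g$ has no periodic attractor, and by Theorem 1 it is eventually expanding. All its iterates are affine on each $D(\xi)$, so these intervals are points. Hence $h$ is continuous. The same holds on every component, so $m$ is a non-atomic probability $\nu_t$ with support $A$.

Use $\nu_t$ as length on $A$. Then $f|A$ becomes a transitive, eventually expanding piecewise affine map, and $L_t$ becomes its Perron–Frobenius operator. This change of coordinate preserves $BV$. The spectral assertions now follow from (R3).

For arbitrary real $t$ we have $\nu_t(L_t^n1)=e^{nP(t)}$, and so $P(t)=\lim\frac1n\log\|L_t^n1\|_\infty$. It follows that $|P(t)-P(t')|\le\|t-t'\|_\infty$. By this continuity, $e^{P(t)}$ agrees locally with the analytic continuation of an isolated simple eigenvalue. So $P$ and the normalized eigenfunctional $\nu_t$ are analytic [Ka, Chapter VII]. ∎

Clearly $P(t+s\mathbf 1)=P(t)+s$. Let $\rho_t$ be the eigenfunction with $\nu_t(\rho_t)=1$. Differentiating the eigenvalue equation gives
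$$\partial P/\partial t_i=\nu_t(1_{I_i}\rho_t).\tag{9}$$

### 3.2. The whole interval

Let $A_1,\dots,A_k$ be the attractors, and let $P_j$ and $\nu_{j,t}$ be given by Proposition 5. Put $Y=I\setminus\bigcup A_j$, and let $N_t=1_YL_t$ act on $BV(Y)$. Let $\Omega$ be the open set of real $t$ for which $N_t$ has spectral radius less than $1$. If $Y$ is empty, then $\Omega=\mathbb R^{d+1}$. Set
$$Z=\{t\in\Omega:P_1(t)=\dots=P_k(t)=0\}.$$

For $t\in\Omega$, consider the functional
$$\varphi\longmapsto\nu_{j,t}\Big(1_{A_j}\big[\varphi+L_t(1-N_t)^{-1}(1_Y\varphi)\big]\Big).\tag{10}$$
Expanding $(1-N_t)^{-1}=\sum N_t^n$ shows that this is a finite non-atomic measure. Its successive terms are weighted pull-backs of $\nu_{j,t}$ under the branches of first entry into $A_j$. Let $m_{j,t}$ be this measure normalized to have mass $1$. It depends analytically on $t$ as an element of $BV^*$.

For $a\in\Delta_k$, put $m_{t,a}=\sum a_jm_{j,t}$. This measure has full support, since by (R3) every interval contains a subinterval that is eventually mapped into an attractor.

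**Lemma 6.** *The non-atomic, fully supported probabilities satisfying (8) are exactly the measures $m_{t,a}$ with $t\in Z$ and $a\in\Delta_k$.*

*Proof.* Let $t\in Z$. A bounded functional $m$ satisfies $m\circ L_t=m$ if and only if two conditions hold:

* its restriction to each $BV(A_j)$ is a multiple of $\nu_{j,t}$;
* $m((1-N_t)\varphi)=m(1_{I\setminus Y}L_t\varphi)$ for all $\varphi\in BV(Y)$.

The solutions are exactly the linear combinations of the functionals (10). A fully supported probability must have positive coefficients, since it gives positive mass to each $A_j$.

It remains to show that $t\in Z$ whenever a measure $m$ as in the lemma exists. The corresponding map $g\in[f]$ is eventually expanding by Theorem 1, and $L_t$ is conjugate to its Perron–Frobenius operator. Applying (R3) on each attractor gives $P_j(t)=0$.

Since $N_t^n=1_YL_t^n$ on $BV(Y)$, the essential spectral radius of $N_t$ is less than $1$. If $N_t\varphi=\zeta\varphi$ with $|\zeta|\ge1$, then
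$$m(|\varphi|)\le m(N_t^n|\varphi|)=\int_{f^{-n}Y}|\varphi|\,dm\longrightarrow0$$
by (R3) applied to $g$. So $\varphi=0$, and $t\in\Omega$. ∎

We therefore have a bijection $Z\times\Delta_k\to[f]$.

Use $(t(g);c_1(g),\dots,c_d(g),g(0))$ as analytic coordinates on the open subset of $\mathbb R^{2d+2}$ where the turning points are ordered and the slopes have the same signs as for $f$. In these coordinates the bijection is the restriction of
$$\Psi(t,a)=\Big(t,\ \sum_ja_ju_j(t)\Big),\qquad u_j(t)=\big(m_{j,t}[0,c_1],\dots,m_{j,t}[0,c_d],\,m_{j,t}[0,f(0)]\big).$$

For $t\in Z$, the affine map $a\mapsto\Psi(t,a)$ is injective, so $u_1(t),\dots,u_k(t)$ are affinely independent. Let $O\subset\Omega$ be the open set on which they are affinely independent. It contains $Z$. On $O\times\Delta_k$, the map $\Psi$ is an analytic embedding, because $a$ is recovered analytically as a vector of barycentric coordinates. This proves the main assertion of Theorem 2.

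The derivative of $P_1$ in the direction $\mathbf 1$ equals $1$. So $O\cap\{P_1=0\}$ is an analytic manifold of dimension $d$. The image under $\Psi$ of its product with $\Delta_k$ has dimension $d+k-1$ and contains $[f]$, with equality when $k=1$. This proves (a) and the first statement of (b).

By (9), $\nabla P_j(t(g))$ is the vector of lap masses of the $j$-th absolutely continuous invariant probability of $g$. The rest of (b) follows from the implicit function theorem.

If $f$ is transitive, then $k=1$, $Y=\emptyset$ and $O=\mathbb R^{d+1}$. Each line $t+\mathbb R\mathbf 1$ meets $Z$ exactly once, at $t-P_1(t)\mathbf 1$. This proves (c). ∎

## 4. Proof of Theorem 3

We encode $V$ by equations of a special form. We then build a Markov map in which each attractor imposes one of these equations on the slopes.

### 4.1. A normal form

**Lemma 7.** *There is a system*
$$1+\tau_i=\lambda^{n_i}\prod_{s=1}^{k'}\tau_s^{\,b_{is}}\qquad(1\le i\le k)\tag{11}$$
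*in positive unknowns $\lambda,\tau_1,\dots,\tau_{k'}$, where $k'\ge k$, with the following properties. The $n_i$ are positive integers and the $b_{is}$ are integers. For each $s\le k$, at most one $b_{is}$ is odd. The solution set $S$ is homeomorphic to $V\times\mathbb R^m$ for some $m$.*

*Proof.* Write each real coordinate as $z-1/z$ with $z>0$. Replace each inequality $Q>0$ by $Q=z$, with a new positive variable $z$. After clearing denominators and moving terms, every equation equates two sums of monomials with coefficient $1$. We add $1$ to both sides to make these sums nonempty.

Repeatedly replace a sum $w+w'$ of two monomials by $wz$, introducing new variables $z,\sigma$ and the equations $1+\sigma=z$ and $\sigma w/w'=1$. The new variables are continuous functions of the old ones. We arrive at a system whose positive solution set is homeomorphic to $V$ and whose equations have two types:

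* $1+\sigma=z$;
* $w=1$, where $w$ is a Laurent monomial.

Each $\sigma$ occurs in exactly one equation of each type.

Introduce a variable $\lambda$. For a Laurent monomial $w$, consider the following equations in three new variables $p,q,x$:
$$1+p=\lambda x,\qquad1+q=\lambda^2x^2,\qquad1+x=\lambda\,w\,q/p.\tag{12}$$
The first two give $q/p=1+\lambda x$, so the third says $1+x=w(\lambda+\lambda^2x)$.

Add one copy of (12) in which $w$ is the constant monomial $1$. It forces $\lambda=1$. Replace each equation $1+\sigma=z$ by $1+\sigma=\lambda z$. Replace each equation $w=1$ by its own copy of (12). Given $\lambda=1$, that copy says exactly that $w=1$, that $x>1$ is arbitrary, and that $p=x-1$ and $q=x^2-1$.

The resulting system has the form (11), where $\tau_1,\dots,\tau_k$ are the variables $\sigma,p,q,x$. Each of these has an odd exponent in at most one right-hand side. ∎

### 4.2. Rows and moves

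Write $\mathbf n=(n_i)_i$ and $b_s=(b_{is})_i$. Fix an even integer $M\ge2$ such that all entries of $M\mathbf n\pm b_s$ are at least $2$.

A *word* is a finite sequence of *strands*, each having a colour in $\{1,\dots,k\}$. Its *count* is the vector of the numbers of strands of each colour. We write $\bar X$ for the reversal of a word $X$. A *row* consists of two words of count $2M\mathbf n$, called its *halves*. Let $L$ be the length of a half. A row is *doubled* if its halves have the same sequence of colours.

A *move* rearranges a row into a new row. It comes with a division of the old row into consecutive *blocks*, on each of which it preserves or reverses order. We use the following moves. In the first two kinds, the blocks are the two halves.

1. **Swap and reversal.** Exchange the halves, or reverse each half.

2. **Crossing at $j$**, for $1\le j<L$:
$$XY\mid X'Y'\ \longrightarrow\ X\bar Y'\mid\bar X'Y,$$
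where $X$ and $X'$ have length $j$ and equal counts. If the last strands of $X$ and $Y'$ have the same colour, we may also exchange them in the new row, where they are adjacent. We call this a *twisted* crossing. It is still monotone on each block.

3. **Move of type $s$, for $s>k$.** A row $AB\mid W$ in which $B$ has count $M\mathbf n+b_s$ is left unchanged. The blocks are $A$, $B$ and $W$.

4. **Move of type $s$, for $s\le k$ (a fold):**
$$AB\mid W\ \longrightarrow\ A\bar B\mid W.$$
Here $B$ has count $M\mathbf n+b_s$, and its colours form a palindrome beginning with $s$. Such a word exists by the parity condition of Lemma 7. The first strand of $B$ is called *folded*, and is cut into two parts. The blocks are $A$ together with the left part (order preserved), the right part together with the rest of $B$ (order reversed), and $W$.

Moves of type $s$ do not change the sequence of colours.

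Two crossings at $j$ take a doubled row $AB\mid A'B'$ to $A\bar B\mid A'\bar B'$. Reversals of final segments generate the symmetric group. So, using moves 1 and 2, we can apply any permutation simultaneously to both halves of a doubled row.

A twisted crossing at $j$, followed by three ordinary ones, exchanges position $j$ of the first half with position $L$ of the second and does nothing else. By conjugating, we can exchange any two strands of the same colour that lie in different halves and at different positions. Each colour occurs at least three times in each half, so these transpositions generate all colour-preserving permutations of a doubled row.

Starting from a doubled row, perform the following sequence of moves.

* For $j=1,\dots,L-1$, perform *round $j$*: two crossings at $j$, a swap, two crossings at $j$, and a swap. A round returns every strand to its place. Each strand is in the second half at the start of exactly two of the four crossings.
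* For each $s\le k'$, permute both halves suitably and make one move of type $s$.
* Restore the initial sequence of colours. Then apply a colour-preserving permutation, chosen so that the whole sequence permutes the positions of each colour in a single cycle.

Identify the last row with the first. We obtain a cyclic sequence of rows in which all strands of a given colour form one cycle.

### 4.3. The Markov model

Place the rows one after another in $(0,1)$, representing the strands by disjoint closed intervals. A *piece* is the convex hull of a block. A *gap* is an interval between consecutive strands within a piece.

Define $f_0$ to be monotone on each piece, in the direction prescribed by the move. It maps each strand, and each part of a folded strand, onto the corresponding strand of the next row. At the cut point of a folded strand it is continuous and has a turning point.

Extend $f_0$ over the complement of the pieces by additional laps, called *connectors*. At each remaining endpoint of a piece, let the graph turn and run to height $0$ or $1$. Complete the graph with laps that map onto $[0,1]$, using at least one such lap. Now every piece is a lap, and the image of every connector contains a strand. Let $d$ be the number of turning points.

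The strands (with the folded ones cut in two), the gaps and the connectors form a Markov partition for $f_0$. Write $i(J)$ for the lap containing an element $J$. A *realization* is a map in $\mathcal F_d$ together with a partition having the same combinatorics. Realizations correspond to vectors $t\in\mathbb R^{d+1}$ and positive lengths $\ell_J$ of sum $1$ satisfying
$$\ell_J=e^{t_{i(J)}}\sum_{J'\subset f_0(J)}\ell_{J'}.\tag{13}$$

**The equations for strands.** Attach a positive variable $y$ to each half of each row. If the half is a single block, put $e^{t_i}=y$ on its lap. In a move of type $s$, put $e^{t_i}=y\tau_s$ on the first block and $e^{t_i}=y$ on the second. The logarithms of the $y$'s and $\tau$'s, together with the $t_i$ of the connectors, are linear coordinates on $\mathbb R^{d+1}$.

Multiply the length ratios around the cycle of colour $i$. The folded strand contributes $y(1+\tau_i)$, and the word $A$ in a move of type $s$ has count $M\mathbf n-b_s$. So the equations (13) for this colour have a positive solution exactly when
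$$(1+\tau_i)\Big(\prod y\Big)^{2Mn_i}\prod_s\tau_s^{\,Mn_i-b_{is}}=1 .$$
The solution is then unique up to scale. This condition is (11), with
$$\lambda=\Big(\prod y\Big)^{-2M}\Big(\prod_s\tau_s\Big)^{-M}.$$
The linear map $\Theta(t)=(\log\lambda,\log\tau_1,\dots,\log\tau_{k'})$ is onto. The strand equations are therefore solvable precisely on
$$\tilde Z=\Theta^{-1}(\log S)\cong S\times\ker\Theta .$$

**The equations for gaps and connectors.** These have the form
$$\ell'=G(t)\ell'+\beta,\tag{14}$$
where $\beta\ge0$ is the contribution of the strands. The nonnegative matrix $G(t)$ is the weighted adjacency matrix of the graph whose vertices are the gaps and connectors, with an edge $J\to J'$ of weight $e^{t_{i(J)}}$ when $J'\subset f_0(J)$.

**Lemma 8.** *Every vertex of this graph has a path to a connector. Moreover, there is $t^0\in\ker\Theta$ such that the sum of $t^0_{i(J)}$ along every cycle of the graph is negative.*

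*Proof.* In round $j$, call a gap *central* if it lies between positions $j$ and $j+1$ of a half. A non-central gap travels through the round with its two neighbouring strands, and returns to its place. At a crossing, the central gaps behave as follows:

* the central gap of the second half maps onto the space between the new halves, which consists of connectors;
* the central gap of the first half covers those connectors, the two new central gaps, and the images of the non-central gaps of the second half.

Every gap has a successor in the graph. A path of gaps that runs through all the rounds is central at the start of some round. This proves the first assertion.

In each crossing of the rounds, put $t^0=-1$ on the first half and $t^0=+1$ on the second. Put $t^0=0$ on all other pieces. Then $\Theta(t^0)=0$, whatever values $t^0$ takes on the connectors. The sum of $t^0$ over a round is $0$ for each strand, and so also for each non-central gap.

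Consider a path that avoids connectors and is central at the start of a round. As long as it stays central, it must be in the first half at each crossing. If this lasts through all four crossings, its sum over the round is $-4$.

Otherwise, at some crossing it passes to the image of a non-central gap of the second half, and afterwards travels with a neighbouring strand. Compare the path with that strand. At earlier crossings the path received the smallest possible value, $-1$. At this crossing it receives $-1$ while the strand receives $+1$. Afterwards they receive equal values. So its sum over the round is at most $-2$.

Hence every cycle that avoids connectors has negative sum. There are finitely many simple cycles. Taking $t^0$ sufficiently negative on the connectors makes all their sums negative. ∎

Let $q(t)$ be the logarithm of the spectral radius of $G(t)$. It is finite, since a lap mapping onto $[0,1]$ covers itself, and it is continuous.

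The vector $\beta$ is positive on every connector. By Lemma 8, $\sum_{j<m}G^j\beta$ is strictly positive for large $m$. A positive solution of (14) therefore satisfies $G^m\ell'<\ell'$ in every coordinate, which forces $q(t)<0$. Conversely, if $q(t)<0$, then $(1-G)^{-1}\beta$ is the unique solution, and it is positive. So the space of realizations is homeomorphic to
$$\big(\tilde Z\cap\{q<0\}\big)\times\Delta_k,\tag{15}$$
where $\Delta_k$ records the relative total lengths of the colours.

By Lemma 8, there are $0<\alpha\le\alpha'$ such that the mean of $t^0$ along every cycle lies in $[-\alpha',-\alpha]$. A long path decomposes into cycles and a remainder of bounded length. Therefore
$$q(t)-\alpha's\le q(t+st^0)\le q(t)-\alpha s\qquad(s>0).$$
It follows that $t\mapsto(t\bmod\mathbb Rt^0,\ q(t))$ is a homeomorphism from $\mathbb R^{d+1}$ onto $(\mathbb R^{d+1}/\mathbb Rt^0)\times\mathbb R$. Since $\tilde Z$ is invariant under translation along $t^0$,
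$$\tilde Z\cap\{q<0\}\cong(\tilde Z/\mathbb Rt^0)\times(-\infty,0)\cong\tilde Z .$$
So the space (15) is nonempty and homeomorphic to $V\times\mathbb R^N$ for some $N$.

### 4.4. The realizations form one conjugacy class

Every realization is eventually expanding. While an orbit stays in gaps and connectors, the reciprocal of its derivative is bounded by an entry of a power of $G(t)$, and these entries decay exponentially. Once the orbit enters a strand of colour $i$, it stays in that cycle. Each full turn then multiplies the absolute derivative by $1+\tau_i$ or by $1+\tau_i^{-1}$.

Any two realizations have the same ordered Markov structure, and their cylinders shrink to points. Matching cylinders gives an increasing conjugacy between them (compare [BC]). Conversely, let $f$ be a realization and let $g\in[f]$. The conjugacy carries the partition of $f$ to one that makes $g$ a realization.

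Finally, the partition is determined by the map and depends continuously on it. Indeed, each partition point is $0$, $1$, a turning point, or an endpoint of a strand. The return map to a folded strand is a full tent map, so every endpoint of a strand is a prescribed iterate of the cut point of the folded strand of its colour.

Thus $[f]$ is homeomorphic to the space (15), and hence to $V\times\mathbb R^N$. ∎
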